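# Exactness of the Braverman–Kazhdan Fourier transform and its involutive extension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group in characteristic $p$ and $\rho$ a representation of its dual group. We prove the exactness conjecture of Braverman and Kazhdan for $\ell$-adic sheaves: the $\rho$-Fourier transform preserves perversity. The proof rests on a t-exact non-abelian Mellin transform. We then extend the $\rho$-Fourier transform to an involutive one for every $(G,\rho)$, on a category of glued perverse sheaves and on its trace functions. Finally, we show that the monoid stacks used by Laumon and Letellier cannot give such an extension in general. In particular they fail for $(\mathrm{GL}_2,\mathrm{Sym}^2)$ in odd characteristic.

## 1. Introduction

Let $k=\overline{\mathbb F}_p$ and $D(X)=D^b_c(X,\overline{\mathbb Q}_\ell)$, with the perverse t-structure. Convolution $*$ has compact supports. Fix a Borel subgroup $B=TU$ of $G$, with Weyl group $W$, and a nontrivial additive character $\psi$.

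View the weights $\lambda_1,\dots,\lambda_d$ of $\rho$ as cocharacters of $T$. Put $\mathcal E=\mathcal L_\psi[1](\tfrac12)$ on $\mathbb G_m$. The $\gamma$-sheaves of Braverman and Kazhdan [BK, C] are
$$\Phi_T=\lambda_{1!}\mathcal E*\cdots*\lambda_{d!}\mathcal E,\qquad \Phi=\mathrm{Ind}_T^G(\Phi_T)^W .$$
The $\rho$-Fourier transform is $F(A)=\Phi*\iota^*A$, where $\iota$ is inversion. Its kernel is $\Phi(xy)$. For $(\mathrm{GL}_N,\mathrm{std})$ it is the Fourier–Deligne transform on matrices, restricted to $\mathrm{GL}_N$.

The Fourier–Deligne transform is t-exact and involutive. Braverman and Kazhdan conjectured that convolution with $\Phi$ is t-exact [BK, Conjecture 1.8]. They assumed that $\rho$ is *positive*: some character of $G$ pairs positively with every $\lambda_i$. Laumon and Letellier asked whether $F$ is the restriction of an involutive transform [LL2].

### Previous results

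* Acyclicity of $\Phi$, recalled as (V) in §2, was proved for $\mathrm{GL}_N$ by Cheng–Ngô [CN], for almost all $p$ by Chen [C], and in general in [BITV, BD]. The trace function of $\Phi$ was identified in [LL1, C].
* Gannon and Ginzburg [GG] proved the $D$-module analogue of the exactness conjecture, for $\rho$ without zero weight. They use a formula involving the centre of $U\mathfrak g$ which, as they note, has no $\ell$-adic analogue. They leave the $\ell$-adic conjecture open.
* The horocycle transform followed by the long intertwining functor is t-exact on character sheaves [BFO, GIT]. See [BY] for a conjecture on conjugation-equivariant sheaves. Gabber and Loeser [GL] constructed a t-exact Mellin transform on tori.
* Laumon and Letellier [LL2] gave involutive extensions on functions for tori, for $\mathrm{SL}_2$ and $\mathrm{PGL}_2$ with $\mathrm{Sym}^2$, and for $(\mathrm{GL}_2,\mathrm{Sym}^2)$ when $p=2$.

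### New results

**Theorem A.** *For every $G$, $\rho$ and $p$, and every $G$-variety $X$, the functor $\Phi*-:D(X)\to D(X)$ is t-exact. In particular, the exactness conjecture holds.*

Left exactness is Artin's theorem, so the content is right exactness. We deduce it from **Theorem B** (§3), which gives a t-exact, conservative Mellin transform on *all* constructible complexes on $G$. No equivariance or tameness is assumed.

Let $z$ denote translation by the central element $\prod_i\lambda_i(-1)$. For matrices it is $x\mapsto -x$.

**Theorem C.** *For every $(G,\rho)$ there is an abelian category $\mathcal P_\rho$ of finite length, with an action of $G(k)\times G(k)$, having the following properties.*

1. *There is an exact functor $j^*:\mathcal P_\rho\to\mathrm{Perv}(G)$ with exact, fully faithful left and right adjoints $j_!$ and $j_*$.*
2. *There is an autoequivalence $\mathcal F$, exchanging the two actions of $G(k)$, with*
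$$\mathcal F^2\cong z,\qquad j^*\mathcal Fj_!\cong F.$$
3. *For $(\mathrm{GL}_N,\mathrm{std})$, $\mathcal P_\rho$ is the quotient of $\mathrm{Perv}(\mathrm{Mat}_N)$ by the objects which, together with their Fourier–Deligne transforms, vanish on $\mathrm{GL}_N$. The Fourier–Deligne transform induces $\mathcal F$.*

*If $G$ is split over $\mathbb F_q$, then moreover:*

4. *The functors $j_{!*}$ and $\mathcal F$ preserve purity, and pure objects are geometrically semisimple.*
5. *The Frobenius traces of objects of $\mathcal P_\rho$ span a Hilbert space containing the functions on $G(\mathbb F_q)$ isometrically. On it, $\mathcal F$ is unitary, has square $z$, and extends the normalized Braverman–Kazhdan operator.*

We do not claim that $\mathcal P_\rho$ is the category of perverse sheaves on a stack. The last theorem shows that the stacks considered so far are insufficient.

All stacks in [LL2] have the form $[M/H]$. Here $M$ is a split normal reductive monoid with unit group $\tilde G$, the subgroup $H$ is central and diagonalizable, and $\tilde G/H=G$. Call such a stack a *monoid solution* if, over every finite extension of $\mathbb F_q$, the Braverman–Kazhdan kernel has a conjugation-invariant extension $\phi$ such that the square of the operator with kernel $\phi(xy)$ is a nonzero scalar times a central translation.

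**Theorem D.** *Let $G=\mathrm{GL}_N$, and let $\rho$ be irreducible of highest weight $(a_1\ge\dots\ge a_N)$. Assume $\sum a_i\neq0$ and $p>a_1-a_N$. If a monoid solution exists, then up to a determinant twist $\rho$ is trivial, standard, or dual to standard.*

## 2. Tools

We omit Tate twists until §5.2. We ignore universal homeomorphisms, which change neither $D(X)$ nor its t-structure. Put $r=\dim T$ and $Y=G/U$, with its right $T$-action, and let $\varpi:G\to Y$ be the projection. We write $\mathcal L_\theta$ for a Kummer sheaf, that is, a tame rank one local system on a torus. We use the following known results.

**Artin's theorem** [BBD, 4.1]. If $f$ is affine, then $f_*$ is right t-exact and $f_!$ is left t-exact.

**Tori** [GL, §3.4]. A perverse sheaf on $T$ has nonnegative Euler characteristic, unchanged by Kummer twists. If $K\in D(T)$ satisfies $H^*_c(T,K\otimes\mathcal L_\theta)=0$ for all $\theta$, then $K=0$.

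**Intertwining functors** [BB; LY, §3]. For a torus action, call a complex *monodromic* if it lies in the thick subcategory generated by the $K$ with $\mathrm{act}^*K\cong\mathcal L_\theta\boxtimes K$ for some $\theta$. For $w\in W$, the correspondence $\{(b,b')\in Y^2:b^{-1}b'\in U\dot wU\}$ defines functors on $D(S\times Y)$, for any variety $S$:
$$I_{w!}=p_{2!}p_1^*[\ell(w)],\qquad I_{w*}=p_{2*}p_1^*[\ell(w)].$$
They compose when lengths add. On monodromic complexes, $I_{w!}$ and $I_{w^{-1}*}$ are mutually inverse, for inverse choices of lifts. Hence, on such complexes, both commute with $f^*,f^!,f_*,f_!$ in the variable $S$.

Put $I=I_{w_0*}$. On monodromic complexes $I\circ I_{w!}$ has the form $I_{v*}$. By Artin's theorem,
$$I\circ I_{w!}\ \text{ is right t-exact.}\tag{1}$$

**Hyperbolic localization** [Br]. Let $\mathbb G_m$ act on a normal variety. Let $j^\pm$ be the inclusions of the attracting and repelling sets, and $p^\pm$ their retractions onto the fixed set. On monodromic complexes there is a natural isomorphism $p^+_!j^{+*}\cong p^-_*j^{-!}$.

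**(V) Acyclicity** [C, BITV, BD]. The sheaf $\Phi$ is conjugation-equivariant, and $\varpi_!\Phi$ is the extension by zero of $\Phi_T$ from $T=B/U\subset Y$.

### A lemma on tori

Consider filtered direct systems $(K_n)$ of complexes of uniformly bounded amplitude. Write $K_n\preceq0$ if the ind-object $({}^pH^iK_n)_n$ is zero for every $i>0$. This property is preserved by extensions and by right t-exact functors. It can be checked on a smooth cover. For a system with several indices, it suffices to check it in some of them, for each fixed value of the others.

Let $\mathcal J_n$ be the local system on $T$ whose fibre is the space of polynomials of degree $<n$ on $X_*(T)\otimes\overline{\mathbb Q}_\ell(1)$, with $\pi_1(T)$ acting by translation. These form a direct system under inclusion. If characters $f_1,\dots,f_r$ form a basis of $X^*(T)_{\mathbb Q}$, this system is equivalent to $\bigotimes_i f_i^*\mathcal J_{n_i}$, built from the analogous sheaves on $\mathbb G_m$.

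**Lemma 1.** *Let $Z\subset T$ be a closed subgroup. Let $\nu:Z\to\mathbb G_m^m\subset\mathbb A^m$ be a surjective homomorphism onto $\mathbb G_m^m$, and let $i:\{0\}\to\mathbb A^m$ be the inclusion. For $K\in D^{\le0}(Z\times S)$,*
$$i^!\nu_!(K\otimes\mathcal J_n)\preceq0.$$

*Proof.* First let $f$ be a function on any variety, with zero locus $i_f$ and complement $j_f$. For perverse $K$, the complex $i_f^!j_{f!}(K\otimes f^*\mathcal J_n)$ lies in degrees $0$ and $1$. Its ${}^pH^1$ is the cokernel of the logarithm of monodromy on $\Psi_f^{\rm un}K\otimes\overline{\mathbb Q}_\ell[x]_{<n}$ [Be]. These cokernels form a zero ind-object, because differentiation is surjective on polynomials. Hence
$$i_f^!j_{f!}(K\otimes f^*\mathcal J_n)\preceq0\qquad(K\in D^{\le0}).\tag{2}$$
For the projection $p:\mathbb G_m\times S\to S$ it follows that $p_!(K\otimes\mathcal J_n)\preceq0$. Indeed, $p_*$ is right t-exact, and the fibre of $p_!\to p_*$ consists of the terms (2) at $0$ and $\infty$.

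Choose the basis $f_1,\dots,f_r$ so that $\nu=(f_1,\dots,f_m)|_Z$, the map $(f_1,\dots,f_s):Z\to\mathbb G_m^s$ is finite and surjective, and the other $f_i$ are trivial on $Z$. Push forward to $\mathbb G_m^s$, and then along the last $s-m$ coordinates. By the previous paragraph we are reduced to $Z=T=\mathbb G_m^m$.

We induct on $m$, the case $m=0$ being trivial. Put $E=i_{f_1}^!\nu_!(K\otimes\bigotimes_i f_i^*\mathcal J_{n_i})$. By (2) we may replace $E$ by ${}^p\tau_{\le0}E$. This is a successive extension of the extensions by zero of its $*$-restrictions to the strata $\mathbb G_m^\Lambda\times S$, where $\Lambda\subset\{2,\dots,m\}$. By the projection formula, each restriction has the form $K'\otimes\bigotimes_{i\in\Lambda}f_i^*\mathcal J_{n_i}$, with $K'\in D^{\le0}$ independent of $(n_i)_{i\in\Lambda}$. The induction hypothesis applies to each. ∎

## 3. The non-abelian Mellin transform

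Define a closed subvariety $\Gamma\subset G\times Y^2$ and a map $\tau:\Gamma\to T$ by
$$\Gamma=\{(x,a,b):a\in xbT\},\qquad a=xb\,\tau(x,a,b).$$
Thus $\Gamma\cong G\times Y\times T$. Fix $\theta$, and put
$$\mathcal K_n=\tau^*(\mathcal L_\theta\otimes\mathcal J_n)[\dim Y+r],$$
extended by zero. For $A\in D(G\times S)$ define
$$\mathsf M_{\theta,n}(A)=I\,\mathrm{pr}_!(A\otimes\mathcal K_n)\in D(S\times Y^2).$$
Here $\mathrm{pr}$ forgets $x$, and $I$ acts in the variable $b$. Let $\mathsf M^i_\theta(A)$ be the ind-perverse sheaf $({}^pH^i\mathsf M_{\theta,n}(A))_n$.

**Theorem B.** *If $A$ is perverse, then $\mathsf M_\theta^i(A)=0$ for $i\ne0$. If also $A\neq0$, then $\mathsf M^0_\theta(A)\ne0$ for some $\theta$.*

Consequently, a complex $A$ has ${}^pH^iA=0$ if and only if $\mathsf M_\theta^i(A)=0$ for all $\theta$.

The statement is local on $S$, so after a closed embedding we may assume that $S$ is smooth. We often omit it from the notation. All constructions below are functorial in $n$.

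### 3.1. Vanishing for $i<0$

We have $\mathsf M_{\theta,n}(A)=\mathrm{pr}_!I(A\otimes\mathcal K_n)$. The composite of $\Gamma$ with the correspondence defining $I$ maps isomorphically onto the open subset of $G\times Y^2$ where $x^{-1}a$ and $b$ define opposite Borel subgroups. Its complement is a Cartier divisor. So $I(A\otimes\mathcal K_n)$ is the $*$-extension of a perverse sheaf along an affine open immersion, and is perverse. Since $\mathrm{pr}$ is affine, Artin's theorem gives $\mathsf M_{\theta,n}(A)\in D^{\ge0}$.

### 3.2. Vanishing for $i>0$

We bound the contribution of each orbit at infinity. Hyperbolic localization was applied to the horocycle transform of character sheaves in [GIT]. Here we apply it to the kernel, so that $A$ needs no symmetry.

**Step 1: compactification.** Let $\overline G$ be the wonderful compactification of $G_{\rm ad}$, and let $\nu:G\to\overline G$ be the natural map. The complex $\nu_!(A\otimes\mathcal K_n)$ is a successive extension of the $*$-extensions of its $!$-restrictions to the $G\times G$-orbits $O$. As $\overline G$ is proper, it suffices to prove for each $O$ that
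$$I\,\mathrm{pr}_{O*}Q_n\preceq0,\qquad Q_n=i_O^!\nu_!(A\otimes\mathcal K_n).\tag{3}$$

We recall the structure of $\overline G$ near $O$ [BrK, §6.1]. The orbit corresponds to a standard parabolic $P=LV$, with opposite $P^-=LV^-$. Let $Z$ be the centre of $L$, and $J$ the set of simple roots outside $L$. These roots identify $\nu(Z)$ with $\mathbb G_m^J$. The inclusion extends to a slice $\mathbb A^J\to\overline G$, which meets $O$ only at its origin $o$. The map
$$G\times\mathbb A^J\times G\to\overline G,\qquad(g,y,h)\mapsto gyh^{-1},$$
is smooth. The map $O\to G/P^-\times G/P$ sending $goh^{-1}$ to $(gP^-,hP)$ is affine, with fibre $L_{\rm ad}$.

**Step 2: a local model.** Pull back along this smooth map, and replace $(a,b)$ by $(g^{-1}a,h^{-1}b)$. Absorb $(g,h)$ into the parameter space $S$. With the usual shift for smooth pullback, $Q_n$ becomes
$$Q'_n=i^!\nu_!(A_0\otimes\mathcal K_n|_Z).$$
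Here $A_0$ is perverse on $Z\times S$, and $\nu:Z\to\mathbb A^J$ and $i:\{0\}\to\mathbb A^J$ are as in Lemma 1.

The kernel $\mathcal K_n|_Z$ is invariant under
$$(y,a,b)\mapsto(y,\,yuy^{-1}a,\,ub),\qquad u\in V.$$
This action extends over $\mathbb A^J$, where $yuy^{-1}$ specializes to $1$ at the origin. Hence $Q_n'$ is $V$-equivariant in $b$. Likewise it is $V^-$-equivariant in $a$. It is also equivariant for the diagonal action of $Z$, and monodromic for the right action of $T\times T$.

Let $w,w'$ range over the minimal length representatives of $W_L\backslash W$. Put
$$Y_w^+=P\dot wU/U,\qquad Y_w^-=P^-\dot wU/U,\qquad Y_w^0=L\dot wU/U.$$
Let $j_w^\pm$ be the inclusions of $Y_w^\pm$ in $Y$, and $p_w^\pm:Y_w^\pm\to Y_w^0$ the retractions. The fibres of $p_w^+$ are $V$-orbits, and those of $p_w^-$ are $V^-$-orbits. They are affine spaces of dimensions $\ell(w)$ and $e_w=\dim V-\ell(w)$, respectively.

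**Step 3: reduction to affine strata.** For $x=goh^{-1}$, the subsets $gY_w^-$ and $hY_{w'}^+$ depend only on $x$. Stratify $O\times Y^2$ by
$$\Sigma_{w'}=\{(x,a,b):b\in hY_{w'}^+\}.$$
The stratum $\Sigma_1$ is closed. By minimality of $w'$, each $b\in hY_{w'}^+$ satisfies $b_1^{-1}b\in U\dot w'U$ for a unique $b_1\in hY_1^+$. This defines $p:\Sigma_{w'}\to\Sigma_1$. In the local model it is $p^+_{w'}$, under the identification $Y_1^+\cong Y^0_{w'}$.

By $V$-equivariance,
$$Q_n|_{\Sigma_{w'}}=p^*C_n[\ell(w')],\qquad C_n=p_!(Q_n|_{\Sigma_{w'}})[\ell(w')].$$
The extension by zero of this restriction is $I_{w'!}C_n$. So $Q_n$ is a successive extension of such complexes, one for each $w'$. Since $I_{w'!}$ commutes with $\mathrm{pr}_{O*}$, statement (1) reduces (3) to $\mathrm{pr}_{O*}C_n\preceq0$.

Stratify $\Sigma_1$ further by the conditions $a\in gY_w^-$. Each resulting stratum is affine over $Y^2$. Indeed, $hP$ is determined by $b$, the point $gP^-$ ranges over a Schubert cell determined by $a$, and $O\to G/P^-\times G/P$ is affine. By Artin's theorem it suffices to show that the $!$-restriction of $C_n$ to each stratum is $\preceq0$.

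We check this in the local model. By $V^-$-equivariance,
$$j_w^{-!}C_n=p_w^{-*}N_n[e_w],\qquad N_n=p^-_{w*}j_w^{-!}C_n[-e_w].$$
It remains to show that $N_n\preceq0$.

**Step 4: computing $N_n$.** Choose a dominant cocharacter $\mu$ with centralizer $L$. The action
$$t\cdot a=\mu(t)\,a\,(w^{-1}\mu)(t)^{-1}$$
on $Y$ has fixed set $Y_w^0$, attracting set $Y_w^+$ and repelling set $Y_w^-$.

The complex $C_n$ is monodromic for this action in the variable $a$. This follows from Step 2, because $Z$ acts on the other factor $Y_{w'}^0$ by right translations. Braden's theorem gives
$$N_n=\mathrm{HL}(Q_n')[\ell(w')-e_w],\qquad \mathrm{HL}=(p_w^+\times p_{w'}^+)_!(j_w^+\times j_{w'}^+)^*.$$
The functor $\mathrm{HL}$ commutes with $\nu_!$ by base change. It also commutes with $i^!$, by Braden's theorem for the product action on $Y^2$. So we only need to compute $\mathrm{HL}(\mathcal K_n|_Z)$.

This complex vanishes unless $w=w'$. If $w=w'$, the support of the kernel in $Z\times(Y_w^+)^2$ is an affine space bundle of rank $\ell(w)$ over its support in $Z\times(Y_w^0)^2$, and $\tau$ is constant on the fibres. The latter support consists of the points $(y,bt,b)$ with $t\in T$, and there $\tau=t\,w^{-1}(y)^{-1}$. Since $\dim Y=\dim Y_w^0+\ell(w)+e_w$, we obtain
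$$N_n=i^!\nu_!\Big(A_0\otimes(\mathcal L_\theta\otimes\mathcal J_n)\big(t\,w^{-1}(y)^{-1}\big)\Big)[\dim Y_w^0+r]$$
on $S\times Y_w^0\times T$.

This complex is monodromic in $t$. On such complexes, restriction to $t=1$, shifted by $[-r]$, is t-exact and is faithful on the heart. After this restriction, Lemma 1 applies, with $Z$ embedded in $T$ by $y\mapsto w^{-1}(y)^{-1}$. Thus $N_n\preceq0$, which proves (3).

### 3.3. Conservativity

Suppose that all $\mathsf M^i_\theta(A)$ vanish. Fix $s\in S$ and $a,b\in Y$. Let $K\in D(T)$ be the $!$-pushforward under $\tau$ of the restriction of $A_s$ to $\{x:a\in xbT\}$. As $I$ is invertible,
$$\varinjlim_n H_c^*(T,K\otimes\mathcal L_\theta\otimes\mathcal J_n)=0\quad\text{for all }\theta.$$
Use the sequences $0\to\overline{\mathbb Q}_\ell\to\mathcal J_{n+1}\to\mathcal J_n\to0$, one coordinate at a time. They give $H_c^*(T,K\otimes\mathcal L_\theta)=0$ for all $\theta$, so $K=0$.

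Thus $A_s$ has no compactly supported cohomology on any coset of any conjugate of $U$. Its convolution with the Springer sheaf is therefore zero. The Springer sheaf contains $\delta_1$ as a direct summand, so $A_s=0$. (This last argument is from [MV].) Theorem B is proved. ∎

## 4. Proof of Theorem A

Pulling back along the smooth surjective action map $G\times X\to X$, we may assume that $X=G\times S$, with $G$ acting by left translation.

On $\mathbb G_m\times S$, convolution with $\mathcal E$ is the composite of inversion, extension by zero to $\mathbb A^1\times S$, the Fourier–Deligne transform, and restriction. Each is t-exact. Hence convolution with $\Phi_T$ is t-exact on every $T$-variety.

Let $RA\in D(S\times Y^2)$ be the horocycle transform, whose stalk at $(a,b)$ is $R\Gamma_c(\{x:xb=a\},A)$. Write $*_T$ for convolution using the right $T$-action on $a$. Then
$$\mathsf M_{\theta,n}(A)=I\big(RA*_T(\mathcal L_\theta\otimes\mathcal J_n)\big)[\dim Y+r].$$

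The restriction of $RA$ to $b=gU$ is $\varpi_!(A*\delta_g)$. By conjugation-equivariance and (V),
$$\varpi_!(\Phi*A*\delta_g)\cong(A*\delta_g)*\varpi_!\Phi\cong\varpi_!(A*\delta_g)*_T\Phi_T.$$
These isomorphisms hold in the family over $g\in G$. Since $\varpi^*$ is fully faithful, they give $R(\Phi*A)\cong RA*_T\Phi_T$. Therefore, compatibly with $n$,
$$\mathsf M_{\theta,n}(\Phi*A)\cong\mathsf M_{\theta,n}(A)*_T\Phi_T.$$

Let $A$ be perverse. Theorem B and the torus case give $\mathsf M^i_\theta(\Phi*A)=0$ for all $\theta$ and all $i\neq0$. By Theorem B again, $\Phi*A$ is perverse. ∎

## 5. Proof of Theorem C

### 5.1. Construction

We glue two copies of $\mathrm{Perv}(G)$, following the method of Kazhdan and Laumon [KL]. Let $\bar\Phi$ and $\bar F$ be defined using $\psi^{-1}$. Then $\bar F\cong zF\cong Fz$. By Theorem A, $F$ and $\bar F$ are exact on $\mathrm{Perv}(G)$. So is the right adjoint $F_*=\mathbb D\bar F\mathbb D$ of $\bar F$.

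Assume first that $\rho$ is positive. Then $\Phi_T$ agrees with its version without compact supports [BK, Theorem 4.2; CN, Appendix B]. Hence $\Phi_T$ and $\Phi$ are pure of weight $0$, and $\mathbb D\bar\Phi\cong\Phi$.

Both sheaves are simple. Indeed, they are semisimple, and each $H_c^*(T,\Phi_T\otimes\mathcal L_\theta)$ is one-dimensional, in degree $0$. By the facts on tori, every nonzero summand of $\Phi_T$ has Euler characteristic $1$, so $\Phi_T$ is simple. By the Springer argument of §3.3, $\varpi_!$ kills no nonzero summand of $\Phi$. So $\Phi$ is simple by (V).

**Lemma 2.** *There are nonzero morphisms of kernels $\epsilon:\bar FF\to\mathrm{id}$ and $\bar\epsilon:F\bar F\to\mathrm{id}$ such that*
$$F\epsilon=\bar\epsilon F,\qquad\bar F\bar\epsilon=\epsilon\bar F.\tag{4}$$
*The pair is unique up to a common scalar.*

*Proof.* For an equivariant perverse sheaf $K$ on $G$, let $\mathrm{rk}K$ be the Euler characteristic of its parabolic restriction to $T$. Parabolic restriction is t-exact [BY], so $\mathrm{rk}$ is additive and nonnegative.

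The kernel of any word in $F,\bar F$ is the pullback, under $xy$ or $xy^{-1}$, of a convolution of copies of $\Phi$, $\bar\Phi$ and their pullbacks by $\iota$. This convolution is perverse by Theorem A, and has $\mathrm{rk}=1$ by (V). Morphisms of these kernels can be computed on $G$, because the pullback is fully faithful on perverse sheaves.

We have
$$\mathrm{Hom}(\bar\Phi*\iota^*\Phi,\delta_1)=H_c^0(G,\bar\Phi\otimes\Phi)^*=\mathrm{End}(\Phi)=\overline{\mathbb Q}_\ell.$$
So $\epsilon$ exists and is unique up to a scalar, and likewise $\bar\epsilon$. Both are epimorphisms, since $\delta_1$ is simple.

By Theorem A, $F\epsilon$ and $\bar\epsilon F$ are epimorphisms too. The space $\mathrm{Hom}(F\bar FF,F)$ has dimension at most one, because $\Phi$ occurs at most once in a sheaf with $\mathrm{rk}=1$. Rescale $\bar\epsilon$ so that $F\epsilon=\bar\epsilon F$.

Similarly $\bar F\bar\epsilon=c\,\epsilon\bar F$ for some scalar $c$. Then $\bar FF\epsilon=c\,\epsilon\bar FF$. The composites $\epsilon\circ\bar FF\epsilon$ and $\epsilon\circ\epsilon\bar FF$ are equal and nonzero, so $c=1$. ∎

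Define $\mathcal P_\rho$ to be the category of quadruples $(A,A',u,v)$, where $A,A'\in\mathrm{Perv}(G)$ and
$$u:FA\to A',\quad v:\bar FA'\to A,\qquad v\circ\bar Fu=\epsilon_A,\quad u\circ Fv=\bar\epsilon_{A'}.$$
Kernels and cokernels are computed componentwise, so this category is abelian of finite length. The element $(g,h)$ sends $(A,A')$ to $(gAh^{-1},hA'g^{-1})$.

*Proof of (1).* Let $\vartheta_A:FA\to F_*A$ be adjoint to $\epsilon_A$. Put
$$j^*(A,A',u,v)=A,\quad j_!A=(A,FA,\mathrm{id},\epsilon_A),\quad j_*A=(A,F_*A,\vartheta_A,\mathrm{counit}).$$
By (4), the last two are objects of $\mathcal P_\rho$. A morphism out of $j_!A$, or into $j_*A$, is determined by its first component, which is arbitrary. This gives the adjunctions. Exactness follows from that of $F$ and $F_*$.

*Proof of (2).* A common scalar in $(\epsilon,\bar\epsilon)$ can be absorbed into $v$. So by Lemma 2 the category depends only on the isomorphism classes of the kernels $(F,\bar F)$. The assignment
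$$\mathcal F(A,A')=(A',zA),$$
with $u$ and $v$ exchanged, identifies it with the category attached to $(z\bar F,Fz)\cong(F,\bar F)$. Its square differs from $z$ by a rescaling $(u,v)\mapsto(cu,c^{-1}v)$, and such a rescaling is isomorphic to the identity. Finally, $j^*\mathcal Fj_!A=FA$.

*Proof of (3).* Let $j:\mathrm{GL}_N\to\mathrm{Mat}_N$ be the inclusion and $\mathrm{FT}$ the Fourier–Deligne transform. The exact functor $(j^*,j^*\mathrm{FT})$ has left adjoint $(A,A')\mapsto j_!A\oplus\mathrm{FT}^{-1}j_!A'$. The multiplication of the resulting monad comes from the morphism of kernels $j_!j^*\to\mathrm{id}$. It gives a pair as in Lemma 2, which is nonzero because it is surjective on $\delta_1$. On the quotient by its kernel, the functor is exact and faithful. It is therefore monadic, by the Barr–Beck theorem.

**General $\rho$.** If $\rho$ is not positive, put $G^+=G\times\mathbb G_m$ and $\rho^+=\rho\boxtimes\mathrm{std}$, which is positive. By construction, $\Phi$ is the $!$-pushforward of $\Phi^+$ to $G$. Shifted pullback embeds $\mathrm{Perv}(G)$ in $\mathrm{Perv}(G^+)$ as a full subcategory closed under subquotients. On it, the functors $F,\bar F,F_*,z$ of $G^+$ restrict to those of $G$. Define $\mathcal P_\rho\subset\mathcal P_{\rho^+}$ by requiring $A$ and $A'$ to lie in this subcategory. Properties (1) and (2) are inherited.

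### 5.2. Traces and weights

Let $G$ be split over $\mathbb F_q$, and identify $\overline{\mathbb Q}_\ell$ with $\mathbb C$. The construction above works for mixed sheaves over $\mathbb F_q$. Write $t_A$ for the trace function of $A$.

Suppose that an irreducible representation $\pi$ occurs in a Deligne–Lusztig character with Kummer sheaf $\mathcal L_\theta$. Put
$$m(\pi)=m(\theta)=\#\{i:\lambda_i^*\mathcal L_\theta\text{ is trivial}\}.$$
By [LL1, C], $t_\Phi$ is a constant multiple of the Braverman–Kazhdan kernel. It acts on $\pi$ by a product of normalized Gauss sums, of absolute value $q^{-m(\pi)/2}$.

Decompose the functions on $G(\mathbb F_q)$ accordingly as $\mathcal C=\bigoplus_m\mathcal C_m$, and put $\mathcal C_+=\bigoplus_{m>0}\mathcal C_m$. The operators $F$ and $\bar F$ are adjoint and preserve each $\mathcal C_m$. Moreover
$$\bar FF=F\bar F=q^{-m}\quad\text{on }\mathcal C_m.\tag{5}$$

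**Lemma 3.** *If $\epsilon_A=0$ or $\bar\epsilon_A=0$, then $t_A\in\mathcal C_+$.*

*Proof.* We treat $\epsilon$. Pulling back to $G^+$ if necessary, we may assume that $\rho$ is positive. Then $\epsilon$ is convolution with an epimorphism $e:\bar\Phi*\iota^*\Phi\to\delta_1$. Its parabolic restriction is a nonzero map $e_T:\bar\Phi_T*\iota^*\Phi_T\to\delta_1$, which is unique up to a scalar.

On $\mathbb G_m$, the corresponding map for $\mathcal E$ has constant kernel. The convolution of its pushforwards under the $\lambda_i$ therefore becomes invertible after convolution with $\mathcal L_\theta$, whenever $m(\theta)=0$. Such $\theta$ exist, so this convolution is a nonzero multiple of $e_T$.

For such $\theta$, (V) and the projection formula give
$$\ker(e)*\mathrm{Ind}(\mathcal L_\theta)=\mathrm{Ind}(\ker(e_T)*\mathcal L_\theta)=0.$$
Thus $e*A*\mathrm{Ind}(\mathcal L_\theta)$ is both zero and invertible. Hence $A*\mathrm{Ind}(\mathcal L_\theta)=0$.

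Every Deligne–Lusztig character is, up to sign, the trace function of the corresponding $\mathrm{Ind}(\mathcal L_\theta)$ for a suitable Frobenius structure [Lu, Sh]. So $t_A$ has no component in $\mathcal C_0$. ∎

*Proof of (5).* The trace of $(A,A',u,v)$ is the pair $(t_A,t_{A'})$. The kernel and cokernel of $j_!A\to(A,A',u,v)$ have zero first component, so $\bar\epsilon$ vanishes on their second components. By Lemma 3, all traces lie in
$$\mathcal S_\rho=\{(a,a')\in\mathcal C^2:a'-Fa\in\mathcal C_+\}.$$
The pairs $(a,Fa)$ and $(\bar Fa',a')$ are linear combinations of traces, and they span $\mathcal S_\rho$ by equation (5). Define
$$\|(a,a')\|^2=\|a\|^2+\sum_{m>0}\frac{\|(a'-Fa)_m\|^2}{1-q^{-m}}.$$
Then $a\mapsto(a,Fa)$ is an isometry. For $m>0$, the contribution of $\mathcal C_m^2$ equals
$$\frac{\|a_m\|^2+\|a'_m\|^2-2\,\mathrm{Re}\langle Fa_m,a'_m\rangle}{1-q^{-m}}.$$
This is invariant under $\mathcal F(a,a')=(a',za)$. So is the contribution of $m=0$, since $F$ is unitary on $\mathcal C_0$.

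*Proof of (4).* Call an object pure of weight $w$ if both its components are. Clearly $\mathcal F$ preserves purity. Let $A$ be pure, of weight $0$ after a twist. Then $FA$ has weights $\le0$ and $F_*A$ has weights $\ge0$. So $j_{!*}A=(A,\mathrm{im}\,\vartheta_A)$ is pure.

We claim that $\mathrm{Gr}_0\vartheta_A$ is an isomorphism. By exactness, and after extending $\mathbb F_q$, we may assume that $A$ is geometrically simple. For a perverse sheaf $K$ of weights $\le0$, the orthogonality relations [Ka, §1.7] give
$$\limsup\|t_K\|^2=\dim\mathrm{End}_{\rm geom}(\mathrm{Gr}_0K),$$
where the limit is over finite extensions of $\mathbb F_q$. By equation (5), the operators $F$ and $\bar F$ have norm at most $1$. So each of $\mathrm{Gr}_0FA$ and $\mathrm{Gr}_0F_*A=\mathbb D\,\mathrm{Gr}_0\bar F\mathbb DA$ is zero or geometrically simple. This proves the claim if $\vartheta_A\ne0$.

If $\vartheta_A=0$, then $\epsilon_A=0$. By Lemma 3, $t_A$ and $t_{\mathbb DA}=\overline{t_A}$ lie in $\mathcal C_+$ over every extension. The operator norms on $\mathcal C_+$ tend to $0$, so both graded pieces vanish. The claim follows.

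Now let $P$ be pure and $A=j^*P$. By the claim, $j_!A\to P$ factors through $j_{!*}A$, and $P\to j_*A$ lands in $j_{!*}A$. Hence $P=j_{!*}A\oplus(0,A'')$ with $A''$ pure. Both summands are geometrically semisimple, by [BBD, 5.3.8] and because $j_{!*}$ preserves simple objects. ∎

**Remark.** Adding a copy of $(\mathcal C_0,F)$ to $(\mathcal S_\rho,\mathcal F)$ gives an equivariant involutive operator on $\mathcal C\oplus\mathcal C$. This is the space of functions on the stack $G\times[\mathbb A^1/\mathbb G_m]$, in which $G$ is open and dense. So the question of [LL2], read literally, has a positive answer for all split $G$ and all $\rho$. Taken alone, that is just Halmos's unitary dilation. The substance of Theorem C is its realization by exact functors.

## 6. Proof of Theorem D

Suppose that $[M/H]$ is a monoid solution. Embed $H$ in a split torus $H'$ and replace $M$ by $M\times^HH'$. We may thus assume that $H$ is a torus. Functions on the stack over a finite field $\mathbb F$ are then $H(\mathbb F)$-invariant functions on $M(\mathbb F)$. In Steps 1 and 2 we use the same letters for varieties and their $\mathbb F$-points.

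We use the standard structure theory of reductive monoids [Re]. Let $E$ be the set of idempotents in the closure of the maximal torus $\tilde T$, ordered by $e\le f$ if $ef=e$. Then $M=\bigcup_{e\in E}\tilde Ge\tilde G$.

The elements of $E$ correspond to the faces of a $W$-stable cone in $X_*(\tilde T)_{\mathbb R}$, and products correspond to joins of faces. The stabilizer $T_e$ of $e$ in $\tilde T$ is the subtorus spanned by its face. The centralizer $L_e$ of $e$ is the common Levi subgroup of opposite parabolics $L_eV_e$ and $L_eV_e^-$. The stabilizer of $e$ in $\tilde G^2$ consists of the pairs $(vl,v^-l')$ with $le=l'e$. The group $K_e=\{l\in L_e:le=e\}$ is connected and normal in $L_e$, with maximal torus $T_e$.

**Step 1: a regular principal series.** Let $\chi$ be a character of $T$ which is *regular*, meaning that its stabilizer in $W$ is trivial. Inflate it to $\tilde T$. Let $\pi$ be the corresponding irreducible principal series representation, with an invariant inner product, and put
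$$E_\chi=\{e\in E:\chi|_{T_e}=1\}.$$
For $e\in E_\chi$, regularity shows that $T_e$ contains no coroot. Hence $K_e=T_e$ is central in $L_e$.

Let $\mathcal V$ be the space of $\tilde G^2$-equivariant maps $\Theta:M\to\mathrm{End}(\pi)$, with the $L^2$ inner product. The value $\Theta(e)$ is an arbitrary $K_e$-invariant element of $\mathrm{Hom}_{L_e}(\pi_{V_e^-},\pi^{V_e})$. Both modules are sums of the distinct irreducible principal series $\mathrm{Ind}^{L_e}(w\chi)$, for $w\in W_{L_e}\backslash W$.

It follows that $\mathcal V$ has an orthogonal basis $(\Theta_f)_{f\in E_\chi}$. Here $\Theta_f$ is supported on $\tilde Gf\tilde G$, and $\Theta_f(f)$ is supported on the summand $\mathrm{Ind}^{L_f}\chi$.

For $e\in E_\chi$, the monoid $M$ acts on $\mathbb C[\tilde Ge]$ by left multiplication, products outside $\tilde Ge$ being set to zero. The resulting representation
$$\pi_e=\mathbb C[\tilde Ge]\otimes_{L_e}\mathrm{Ind}^{L_e}\chi$$
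restricts to $\pi$ on $\tilde G$. So it defines an element of $\mathcal V$. We claim that, after rescaling the basis,
$$\pi_e=\sum_{f\ge e}\Theta_f.\tag{6}$$

To see this, write $f=\lim_{t\to0}\mu(t)$ with $\mu$ in the interior of its face. If $ge\in fM$, then $gL_eV_e$ is fixed by $\mu$. Hence $fM\cap\tilde Ge$ is the union of the sets $L_f\dot weL_e$ with $w(e)\le f$. For these $w$ we have $L_{w(e)}\subset L_f$, since $L_{w(e)}$ centralizes $T_f\subset T_{w(e)}$. So the image of the idempotent $\pi_e(f)$ is the sum of the corresponding representations $\mathrm{Ind}^{L_f}(w\chi)$. By regularity it contains $\mathrm{Ind}^{L_f}\chi$ exactly when $e\le f$. Scaling each $\Theta_f(f)$ to be idempotent gives (6).

**Step 2: consequences of involutivity.** By (6), the normalized Gram matrix of the basis $(\pi_e)$ is
$$\Omega_{ef}=\sum_{g\ge e,\ g\ge f}\|\Theta_g\|^2/\|\Theta_1\|^2 .$$
All its entries are positive. By Möbius inversion, $(\Omega^{-1})_{ef}=0$ unless $e$ and $f$ have a common lower bound in $E_\chi$.

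Let $\mathcal T$ be the operator with kernel $\phi(xy)$. Since $\phi$ is conjugation-invariant, its components of types $\pi$ and $\bar\pi$ are linear combinations of the functions $\mathrm{tr}\,\pi_e$ and of their conjugates, respectively. Multiplicativity of the $\pi_e$ and Schur orthogonality give scalars $d_e,d'_e$ with
$$\mathcal T\pi_f=\sum_e d_e\Omega_{ef}\,\pi_e^\dagger,\qquad\mathcal T\pi_f^\dagger=\sum_e d'_e\Omega_{ef}\,\pi_e,$$
where $\dagger$ is the pointwise adjoint. Involutivity therefore implies
$$d'_e\,\Omega_{ef}\,d_f=c\,(\Omega^{-1})_{ef},\tag{7}$$
where $c\ne0$ and $|c|$ is independent of $\chi$. In particular all $d_e$ and $d_e'$ are nonzero. So all entries of $\Omega^{-1}$ are nonzero, and we conclude:

**(a)** *$E_\chi$ is closed under products.*

Next restrict $\mathcal T\pi_1$ and $\mathcal T\pi_1^\dagger$ to $\tilde G$. This shows that $\sum d_e$ and $\sum d'_e$ are the gamma factors of $\pi$ and its dual. By (7), the absolute value of their product depends only on $\Omega$. Hence so does $m(\pi)$.

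Let $E_0=\{e:T_e\subset H\}$. These idempotents are central, and for them $\|\Theta_e\|^2/\|\Theta_1\|^2=|\tilde Ge|/|\tilde G|$. So $m(\pi)$ is the same for all regular $\chi$ with $E_\chi=E_0$. For large $\mathbb F$, a generic $\chi$ has $E_\chi=E_0$ and $m(\pi)=0$, because $\rho$ has no zero weight. We conclude:

**(b)** *For large $\mathbb F$, if $m(\pi)>0$, then $\chi$ is trivial on some ray $\mu$ of the cone whose image $\bar\mu\in X_*(T)$ is nonzero.*

Here a ray is identified with its primitive cocharacter.

**Step 3: the contradiction.** As $\mathbb F$ varies, represent the characters $\chi$ by points $s\in T^\vee(k)$. Then $\chi\circ\mu=1$ if and only if $\bar\mu(s)=1$, and $\chi$ is regular if and only if the coordinates of $s$ are distinct.

Let $\lambda=(a_1,\dots,a_N)$. Since $\sum a_i\ne0$, regular points are dense in every component of $\ker\lambda$. By (b), every component lies in one of the finitely many subgroups $\ker\bar\mu$. Take a component generating the cyclic group $\pi_0(\ker\lambda)$. We obtain a ray $\mu$ with $\ker\lambda\subset\ker\bar\mu$. In particular, $\bar\mu$ is a nonzero rational multiple of $\lambda$.

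Let $\sigma$ be the transposition $(1\,N)$, with coroot $\alpha^\vee$.

*Suppose that $a_1-a_N\ge2$.* Choose a regular $s$ such that $s_1/s_N$ has order $a_1-a_N$. This is possible because $p>a_1-a_N$. Multiply $s$ by a scalar so that $\lambda(s)=1$. Then also $(\sigma\lambda)(s)=1$, so $\chi$ is trivial on the rays $\mu$ and $\sigma\mu$. By (a), it is trivial on the torus of their join. That torus contains $\alpha^\vee$, since $\mu-\sigma\mu$ is a nonzero multiple of $\alpha^\vee$. Hence $s_1=s_N$, a contradiction.

*Suppose that $\rho$ is a twist of $\Lambda^j$ with $2\le j\le N-2$.* Let $\sigma'$ be the transposition of $2$ and $N-1$. Choose a regular $s$ with $s_1s_2=s_{N-1}s_N$ and $\lambda(s)=1$. Then $\chi$ is trivial on $\mu$ and $\sigma\sigma'\mu$. Since
$$\mu+\sigma\sigma'\mu=\sigma\mu+\sigma'\mu,$$
their join contains $\sigma\mu$. Again (a) gives $s_1=s_N$, a contradiction.

The remaining representations are those listed in the theorem. ∎
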